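\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\pr}{pr}

\title{Smaller weak $\varepsilon$-nets in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

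\begin{abstract}
We study weak $\eps$-nets for convex sets. We show that for $d\geq 3$ and $\gamma>0$, every finite subset of $\RR^d$ has a weak $\eps$-net of size $O(\eps^{-\lfloor (3d+2)/4\rfloor-\gamma})$. This improves the bounds of Rubin in every dimension $d\geq 3$, and lowers the exponent from $d-O(1)$ to $\frac34 d+O(1)$. The proof goes through a selection theorem for halfspace depth. It uses fast-growing indiscernible sequences, in the manner of the work of Bukh and Matou\v{s}ek and of Chernikov, Starchenko and Thomas on Ramsey functions. We also show that one-sided $\eps$-approximants of polynomial size exist, where Bukh and Nivasch had obtained a tower-type bound.
\end{abstract}

\maketitle

\section{Introduction}

We begin with a basic result of combinatorial convexity. Let $P\subseteq\RR^d$ be finite and let $0<\eps\leq\frac12$. A set $Y\subseteq\RR^d$ is a \emph{weak $\eps$-net} for $P$ if it meets every convex set containing at least $\eps|P|$ points of $P$. The points of $Y$ need not belong to $P$.

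\begin{fact}[Alon, B\'ar\'any, F\"uredi, Kleitman \cite{ABFK}]
For all $d$ and $\eps$ there is a number $f$ such that every finite $P\subseteq\RR^d$ has a weak $\eps$-net with at most $f$ points.

We write $f_d(\eps)$ for the least such $f$.
\end{fact}

The growth of $f_d(\eps)$, for fixed $d$ and $\eps\to 0$, is a long-standing problem of discrete geometry (see \cite[Chapter 10]{Mat}). Among other things it governs the bounds in the $(p,q)$-theorem of Alon and Kleitman \cite{AK}. The best estimates known to us are listed below, where $\gamma>0$ is arbitrary.

\begin{fact}\label{fac:known}
\begin{enumerate}
\item \cite{CEG, MW} $f_d(\eps)=O(\eps^{-d}\log^{b}(1/\eps))$ for some $b=b(d)$.
\item \cite{Rub2} $f_2(\eps)=O(\eps^{-3/2-\gamma})$.
\item \cite{Rubd} For $d\geq3$ we have $f_d(\eps)=O(\eps^{-\alpha_d-\gamma})$, where $\alpha_3\approx2.558$, $\alpha_4\approx3.48$ and $\alpha_d=\frac12(d+\sqrt{d^2-2d})$ for $d\geq5$.
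\item \cite{BMN} $f_d(\eps)=\Omega(\eps^{-1}\log^{d-1}(1/\eps))$.
\end{enumerate}
\end{fact}

All of these upper bounds have exponent larger than $d-1$. Whether the exponent can be made smaller than $(1-c)d$, for some absolute $c>0$ and all large $d$, has been open since the first bounds were proved. In this paper we show that it can.

\begin{thm}\label{thm:main}
For every $d\geq3$ and $\gamma>0$ we have
\[ f_d(\eps)=O\bigl(\eps^{-\lfloor(3d+2)/4\rfloor-\gamma}\bigr). \]
\end{thm}

For $d=3,4,5,6,7,8$ the exponents are $2,3,4,5,5,6$, up to $\gamma$. In particular Theorem \ref{thm:main} improves Fact \ref{fac:known}(3) for every $d\geq3$. It gives nothing new in the plane, and it does not determine the order of $f_d(\eps)$.

We deduce it from a selection theorem. For a finite non-empty $A\subseteq\RR^d$, the \emph{depth} $\dep(y,A)$ of a point $y$ is the minimum of $|A\cap H|/|A|$ over all closed halfspaces $H$ containing $y$. A finite set is \emph{generic} if the coordinates of its points are algebraically independent.

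\begin{thm}\label{thm:selection}
For every $d\geq3$ and $\gamma>0$ there is some $c>0$ with the following property. Let $0<\eps\leq\frac12$, and let $P\subseteq\RR^d$ be a generic set of size $n$, where $\eps n$ is an integer and $n$ is large enough in terms of $d$ and $\eps$. Then for every probability distribution $\pi$ on the subsets of $P$ of size $\eps n$ there is some $y\in\RR^d$ with
\[ \EE_{C\sim\pi}\dep(y,C)\geq c\,\eps^{\lfloor(3d+2)/4\rfloor+\gamma}. \]
\end{thm}

Our starting point is the method by which Chernikov, Starchenko and Thomas \cite{CST}, building on Bukh and Matou\v{s}ek \cite{BM}, bound Ramsey functions of definable relations. It has two parts. Indiscernible sequences are modelled by fast-growing ones, on which the relevant conditions are decided by a dominant term. Arbitrary parameters are traded for a bounded number of elements of the finite set at hand, so that the possibilities can be counted.

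In Section \ref{sec:growing} we apply the first part, with cross-ratios in pencils of hyperplanes as the growing quantities. The outcome is that $m$ random points of an unknown large set $S\subseteq P$ name a short list of flats of dimension $d-m$, one of which is likely to contain a deep point of $S$. In Section \ref{sec:selection} we prove Theorem \ref{thm:selection}. In the spirit of the second part, we describe a deep point by $m$ points of $P$ together with $d-m$ of the sets $C$, and we count the descriptions. The difficulty is that an intersection of several sets $C$ may lie in a small cap of one of them. By the Upper Bound Theorem, more than $d/2$ points are rarely in a small cap, so if this happens often then such tuples belong to unusually many sets $C$. The gain pays for the loss of depth once $m-\lfloor d/2\rfloor\geq d-m$, which explains our exponent. Theorem \ref{thm:main} is derived in Section \ref{sec:nets}.

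Several ingredients are due to others. Lemma \ref{lem:frame} is a form of P\'or's universality theorem for vector sequences \cite{Por}. Points lying in all suitably interleaved simplices were used for weak nets on convex curves in \cite{CEG, AKNSS}, and studied for homogeneous sequences in \cite{BLN}. The passage through linear programming duality follows \cite{AK}, and the moment computation in Section \ref{sec:selection} is a form of dependent random choice \cite{FS}. Weak nets were built from small random samples, in a different way, in \cite{MR}.

Finally, in Section \ref{sec:approx} we consider a stronger notion. A non-empty finite multiset $Y$ is a \emph{one-sided $\eps$-approximant} for $P$ if $|Y\cap F|/|Y|\geq|P\cap F|/|P|-\eps$ for every convex set $F$. Bukh and Nivasch \cite{BN} proved that the size of $Y$ can be bounded in terms of $d$ and $\eps$. Their bound is a tower whose height grows with $d$. We show that a polynomial suffices.

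\begin{thm}\label{thm:approx}
Every finite non-empty $P\subseteq\RR^d$ has a one-sided $\eps$-approximant of size $O(\eps^{-(d+3)}\log^2(1/\eps))$.
\end{thm}

Logarithms are to base $2$. Implicit constants may depend on $d$ and $\gamma$, but not on $P$ or $\eps$.

\section{Preliminaries on depth}\label{sec:prelim}

For $0<t\leq1$, let $\core_t(A):=\{y:\dep(y,A)\geq t\}$. By the separation theorem,
\begin{equation}\label{eq:core}
\core_t(A)=\bigcap\bigl\{\conv(A'):A'\subseteq A,\ |A\setminus A'|<t|A|\bigr\}.
\end{equation}
So $\core_t(A)$ is compact and convex. By the centerpoint theorem it is non-empty for $t\leq\frac1{d+1}$. We write $\pr_j$ for the projection onto the first $j$ coordinates.

\begin{lem}\label{lem:lift}
Let $A\subseteq\RR^d$ be generic and let $y'\in\core_t(\pr_{d-\ell}A)$. Then the $\ell$-dimensional flat $L=\pr_{d-\ell}^{-1}(y')$ meets $\core_{t/(\ell+1)}(A)$.
\end{lem}
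\begin{proof}
Take $\ell+1$ subsets of $A$, each omitting fewer than $\frac{t}{\ell+1}|A|$ points. Their intersection $A'$ omits fewer than $t|A|$ points. So $y'\in\conv(\pr_{d-\ell}A')$ by \eqref{eq:core}, that is, $L$ meets $\conv(A')$. Now apply Helly's theorem in $L$, and \eqref{eq:core} again.
\end{proof}

Next we recall what we need about VC-dimension.

\begin{fact}\label{fac:vc}
Let $\CQ$ be a family of VC-dimension at most $D$, let $\nu$ be a finitely supported probability measure, and let $0<\beta\leq1$.
\begin{enumerate}
\item \cite{HW, KPW} Some subset of the support of $\nu$, of size $O(D\beta^{-1}\log(2/\beta))$, meets every $Q\in\CQ$ with $\nu(Q)\geq\beta$.
\item \cite{LLS} Some multiset $Y$ of size $O(D\beta^{-2})$ satisfies $\bigl||Y\cap Q|/|Y|-\nu(Q)\bigr|\leq\beta$ for all $Q\in\CQ$.
\end{enumerate}
\end{fact}

\begin{fact}\cite{Kup}\label{fac:polytopes}
For $s\geq 2$, the polytopes in $\RR^d$ with at most $s$ vertices form a family of VC-dimension $O(s\log s)$.
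\end{fact}

Convex sets have infinite VC-dimension. The following corollary lets us replace them by sets with few parameters, as long as we only care about deep points.

\begin{cor}\label{cor:sandwich}
For every $0<t\leq1$ there is a family $\CQ_t$ of VC-dimension $O(t^{-1}\log^2(2/t))$ such that, for every finite non-empty $A\subseteq\RR^d$, some $Q\in\CQ_t$ satisfies $\core_t(A)\subseteq Q\subseteq\conv(A)$.
\end{cor}
\begin{proof}
By Fact \ref{fac:vc}(1) for halfspaces, some $B\subseteq A$ of size at most $s=O(t^{-1}\log(2/t))$ meets every closed halfspace containing at least $t|A|$ points of $A$. A point outside $\conv(B)$ lies in a closed halfspace missing $B$, so it has depth less than $t$. Take for $\CQ_t$ the polytopes with at most $s$ vertices.
\end{proof}

The next fact is a consequence of the Upper Bound Theorem.

\begin{fact}[Clarkson, Shor \cite{CS}]\label{fac:CS}
For fixed $m\geq 1$, a generic set $R\subseteq\RR^d$ has $O(|R|^{\lfloor d/2\rfloor})$ subsets of size $m$ of the form $R\cap H$ with $H$ a halfspace.
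\end{fact}

\begin{lem}\label{lem:shallow}
Fix $m\geq\max(2,\lfloor d/2\rfloor)$. Let $C\subseteq\RR^d$ be generic and $0<\tau\leq1$. The number of $m$-tuples of distinct points of $C$ contained in some closed halfspace $H$ with $|C\cap H|\leq\tau|C|$ is $O(\tau^{m-\lfloor d/2\rfloor}|C|^m)$.
\end{lem}
\begin{proof}
Let $s=\lfloor\tau|C|\rfloor$. We may assume $s\geq m$. Form $R\subseteq C$ by taking each point independently with probability $1/s$. For each tuple in question, $R\cap H$ consists exactly of the points of the tuple with probability at least $s^{-m}(1-1/s)^s\geq s^{-m}/4$. Since $|C|/s\geq1$, we have $\EE|R|^{\lfloor d/2\rfloor}=O((|C|/s)^{\lfloor d/2\rfloor})$. By Fact \ref{fac:CS}, the number of tuples is $O(s^m(|C|/s)^{\lfloor d/2\rfloor})$.
\end{proof}

Finally, we record the usual proof of the fractional Helly theorem \cite{KL} (see \cite[Section 8.1]{Mat}) in the form that we will use.

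\begin{lem}\label{lem:helly}
Let $L$ be a flat of dimension $\ell\geq1$. Consider finitely many compact convex sets with non-negative weights of total $p$, and assume that each point of $L$ belongs to sets of total weight at most $\beta$. Then the $(\ell+1)$-tuples of these sets having a common point in $L$ have total product weight at most $(\ell+1)\beta p^\ell$.
\end{lem}
\begin{proof}
Order $L$ lexicographically in some affine coordinates. Let $y$ be the least common point in $L$ of such a tuple. Apply Helly's theorem in $L$ to the $\ell+1$ sets together with the convex set of points preceding $y$. It shows that $y$ is already the least common point in $L$ of some $\ell$ of the sets. There are $\ell+1$ choices for the position of the omitted set. Once the other sets are chosen, $y$ is determined, and the omitted set must contain it.
\end{proof}

\section{Fast-growing sequences and deep flats}\label{sec:growing}

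In this section and the next two we fix $d\geq3$ and put
\[ m:=\lfloor(3d+2)/4\rfloor,\qquad k:=m-1,\qquad \ell:=d-m. \]
Checking the four residues of $d$ modulo $4$, we see that
\begin{equation}\label{eq:param}
k\geq1,\qquad \ell\geq1,\qquad m-\lfloor d/2\rfloor\geq\ell .
\end{equation}
Let $P\subseteq\RR^d$ be a generic set of size $n$. For $x\in\RR^d$ let $v(x):=(1,\pr_kx)\in\RR^{k+1}$. A sequence of distinct points of $P$ is \emph{$j$-homogeneous} if all of its increasing $(j+1)$-tuples have the same orientation after applying $\pr_j$.

\subsection{Pencils}

Let $T\subseteq P$ have $k-1$ elements, and let $V_T$ be the two-dimensional quotient of $\RR^{k+1}$ by the span of $v(T)$. The points of $P\setminus T$ give distinct points of the projective line of $V_T$, so they are arranged in a cycle. Given distinct $a,b,x\in P\setminus T$, write $v(x)=\alpha v(a)+\beta v(b)$ in $V_T$. Then $\alpha,\beta\neq0$, and we put
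\[ \varphi_{T,a,b}(x):=\beta/\alpha,\qquad \gap_T(a,b):=1+|\{x:\varphi_{T,a,b}(x)>0\}|. \]
Thus $\gap_T(a,b)$ is the number of steps from $a$ to $b$ along the cycle, in one of the two directions.

A sequence $u_1,\dots,u_r$ in $P\setminus T$, with $r\geq2$, is a \emph{block over $T$} if the determinants $[u_s,u_t]$ of the images in $V_T$ have the same non-zero sign for all $s<t$. If $T$ consists of terms of a $k$-homogeneous sequence, then any other terms not separated by a member of $T$ form a block over $T$.

\begin{lem}\label{lem:block}
For every block over $T$ there is an injective function $\xi:P\setminus T\to\RR$, increasing along the block, such that whenever $a$ precedes $b$ in the block, $\varphi_{T,a,b}(x)$ is a positive constant multiple of
\[ \frac{\xi(x)-\xi(a)}{\xi(b)-\xi(x)}. \]
In particular, $\gap_T(a,c)=\gap_T(a,b)+\gap_T(b,c)$ whenever $a,b,c$ occur in this order in the block.
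\end{lem}
\begin{proof}
The linear form $[u_1,\cdot\,]+[\,\cdot,u_r]$ has constant non-zero sign on the block. Changing its sign if necessary and perturbing it, we get a linear form $f$ on $V_T$ that is positive on the block and non-zero on $P\setminus T$. Let $g$ be a linear form independent of $f$, and let $\xi=g/f$. Since $[a,b]$ is a constant multiple of $f(a)f(b)(\xi(b)-\xi(a))$, we can choose the sign of $g$ so that $\xi$ increases along the block. The displayed quotient equals $\beta f(b)/(\alpha f(a))$.
\end{proof}

\subsection{Fast sequences}

Let $h:=20k$.

\begin{defn}
Let $a,b,c,e$ be a block over $T$. It is \emph{growing} if $\varphi_{T,a,e}(c)\geq h\,\varphi_{T,a,e}(b)$. It is \emph{balanced} if
\[ \gap_T(b,c)\geq\min\bigl(\gap_T(a,b),\gap_T(c,e)\bigr). \]
A sequence in $P$ is \emph{fast} if it is $k$-homogeneous and $m$-homogeneous and the following holds. In every increasing $(k+3)$-tuple of its terms, and for every $i=1,\dots,k$, the terms in positions $i,\dots,i+3$ are growing and balanced over the other $k-1$ terms.
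\end{defn}

\begin{lem}\label{lem:ramsey}
There is some $M=M(d)$ such that every sequence of $M$ distinct points of $P$ contains a fast subsequence of length $3m+4k$.
\end{lem}
\begin{proof}
First we show that every block $u_1,\dots,u_{2h+2}$ contains a growing quadruple and a balanced quadruple. Let $\xi$ be given by Lemma \ref{lem:block}. For a quadruple $a,b,c,e$ in the block,
\[ \frac{\varphi_{T,a,e}(c)}{\varphi_{T,a,e}(b)}=\frac{\xi(c)-\xi(a)}{\xi(b)-\xi(a)}\cdot\frac{\xi(e)-\xi(b)}{\xi(e)-\xi(c)}, \]
and both factors are at least $1$. Choose $j$ with $\xi(u_{j+1})-\xi(u_j)$ minimal. If $j\leq h+1$, the first factor is at least $h$ for $u_j,u_{j+1},u_{j+h},u_{j+h+1}$. Otherwise the second factor is at least $h$ for $u_{j-h},u_{j-h+1},u_j,u_{j+1}$. As for balance, if $\gap_T(u_2,u_3)\geq\gap_T(u_3,u_4)$ then $u_1,\dots,u_4$ is balanced, and otherwise $u_2,\dots,u_5$ is.

By Ramsey's theorem we may pass to a long subsequence that is $k$-homogeneous and $m$-homogeneous. Colour each increasing $(k+3)$-tuple by recording, for each $i$, whether the quadruple in positions $i,\dots,i+3$ is growing and whether it is balanced. Apply Ramsey's theorem again to get a monochromatic subsequence of length $\max(3m+4k,\,k+2h+1)$. Given $i$, let $T$ consist of its first $i-1$ and last $k-i$ terms. The remaining terms form a block over $T$ of length at least $2h+2$. By the previous paragraph, the common colour records both properties for $i$.
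\end{proof}

The \emph{inner} terms of a fast sequence are those other than its first $k$ and last $k$ terms. In suitable coordinates they grow rapidly. For a linear form $g$ on $\RR^{k+1}$ we abbreviate $g(v(x))$ to $g(x)$.

\begin{lem}\label{lem:frame}
For every fast sequence $u_1,\dots,u_R$ with $R>2k$ there are linear forms $g_0,\dots,g_k$, positive on the inner terms, such that the ratios $\rho_r:=g_r/g_{r-1}$ satisfy
\[ \rho_r(u_t)\geq h\,\rho_r(u_s) \]
for all $r=1,\dots,k$ and all inner terms $u_s,u_t$ with $s<t$.
\end{lem}
\begin{proof}
Let $g_r$ be a non-zero form vanishing at the first $r$ and the last $k-r$ terms. By $k$-homogeneity it has constant sign on the inner terms, and we make this sign positive. Let $T$ consist of the first $r-1$ and the last $k-r$ terms, and let $a=u_r$ and $e=u_{R-k+r}$. Then $g_r$ vanishes on $T\cup\{a\}$ and $g_{r-1}$ vanishes on $T\cup\{e\}$. So $\rho_r$ is a positive multiple of $\varphi_{T,a,e}$. It remains to note that $a,u_s,u_t,e$ is growing over $T$.
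\end{proof}

For a tuple $\bar x=(x_0,\dots,x_k)$ of distinct points of $P$ and $i=1,\dots,k$, let
\[ T_i:=\{x_0,\dots,x_k\}\setminus\{x_{i-1},x_i\},\qquad \varphi_i:=\varphi_{T_i,x_{i-1},x_i}. \]
Thus $\varphi_i(x)=b_i/b_{i-1}$, where $v(x)=\sum_jb_jv(x_j)$.

\begin{lem}\label{lem:simplex}
Let the inner terms of a fast sequence be, in order,
\[ z_0^-,x_0,z_0^+,\ w_1,w_1',\ z_1^-,x_1,z_1^+,\ \dots,\ w_k,w_k',\ z_k^-,x_k,z_k^+ . \]
Let $y=\sum_j\lambda_jx_j$, where the $\lambda_j$ are positive with sum $1$ and
\begin{equation}\label{eq:box}
\varphi_i(w_i)\leq\lambda_i/\lambda_{i-1}\leq\varphi_i(w_i')\qquad(i=1,\dots,k).
\end{equation}
Then $\pr_my\in\conv\{\pr_mz_j^-,\pr_mz_j^+:0\leq j\leq k\}$.
\end{lem}
\begin{proof}
Let $g_r$ and $\rho_r$ be as in Lemma \ref{lem:frame}. Given positive numbers $s_1,\dots,s_k$, consider the rescaled forms $\hat g_r:=g_r/(s_1\cdots s_r)$, and let $\hat g:=(\hat g_0,\dots,\hat g_k)$. Say that an inner term $u$ has \emph{peak $j$} if
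\[ \rho_r(u)\geq16k\,s_r\ \text{ for } r\leq j,\qquad \rho_r(u)\leq s_r/(16k)\ \text{ for } r>j. \]
In this case $\hat g_r(u)\leq\hat g_j(u)/(16k)$ for all $r\neq j$. So if $p_0,\dots,p_k$ have peaks $0,\dots,k$, the matrix with columns $\hat g(p_j)/\hat g_j(p_j)$ has the form $I+E$, where
\begin{equation}\label{eq:dominant}
\|E\|\leq\tfrac1{16},\qquad\|(I+E)^{-1}-I\|\leq\tfrac1{15}
\end{equation}
in the operator norm on $\ell_\infty$. In particular $g_0,\dots,g_k$ are then linearly independent.

Put $\kappa_i:=g_{i-1}(x_{i-1})/g_i(x_i)$. We first show that
\begin{equation}\label{eq:calibrate}
\tfrac78\,\kappa_i\rho_i(w)\leq\varphi_i(w)\leq\tfrac87\,\kappa_i\rho_i(w)\qquad\text{for } w\in\{w_i,w_i'\}.
\end{equation}
Take $s_i=\rho_i(w)$ and $s_r=\rho_r(w_r)$ for $r\neq i$. Each $x_j$ has peak $j$; let $I+E$ be the corresponding matrix. The vector $\hat g(w)/\hat g_i(w)$ has entry $1$ in positions $i-1$ and $i$, and smaller positive entries elsewhere. If $v(w)=\sum_jb_jv(x_j)$, then applying $(I+E)^{-1}$ to this vector gives the vector with entries $b_j\hat g_j(x_j)/\hat g_i(w)$. By \eqref{eq:dominant}, its entries in positions $i-1$ and $i$ lie in $[\frac{14}{15},\frac{16}{15}]$. The quotient of the latter by the former is $\varphi_i(w)/(\kappa_is_i)$, and \eqref{eq:calibrate} follows.

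Now take instead $s_i=\lambda_i/(\lambda_{i-1}\kappa_i)$. By \eqref{eq:box} and \eqref{eq:calibrate} we have $\frac78\rho_i(w_i)\leq s_i\leq\frac87\rho_i(w_i')$. Since $\frac78h\geq16k$, each of $z_j^-,x_j,z_j^+$ has peak $j$. By the choice of the $s_i$, the number $\lambda_j\hat g_j(x_j)$ does not depend on $j$. Hence $\hat g(y)$ is a positive multiple of $(I+E)\mathbf 1$, where $I+E$ is the matrix of $x_0,\dots,x_k$ for the new scaling and $\mathbf 1=(1,\dots,1)$.

Choose $z_j\in\{z_j^-,z_j^+\}$ for each $j$, and let $I+E'$ be the matrix of $z_0,\dots,z_k$. By \eqref{eq:dominant}, every entry of $(I+E')^{-1}(I+E)\mathbf 1$ is at least $1-\frac1{16}-\frac1{15}\cdot\frac{17}{16}>0$. So $v(y)$ is a positive combination of the $v(z_j)$. Comparing first coordinates, we get
\begin{equation}\label{eq:inside}
\pr_ky\in\conv\{\pr_kz_0,\dots,\pr_kz_k\}.
\end{equation}

It remains to gain one dimension. Let $\psi$ be a non-zero affine function on $\RR^m$ vanishing at $\pr_mx_0,\dots,\pr_mx_k$, and hence at $\pr_my$. By $m$-homogeneity, $\psi$ has opposite signs at $\pr_mz_j^-$ and $\pr_mz_j^+$. Apply \eqref{eq:inside} once choosing every $z_j$ on the positive side, and once choosing every $z_j$ on the negative side. This gives two points of $\conv\{\pr_mz_j^\pm\}$ on the line in $\RR^m$ lying over $\pr_ky$, at which $\psi$ has opposite signs. The point $\pr_my$ lies between them.
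\end{proof}

\subsection{Deep flats}

The intervals in \eqref{eq:box} depend on the points $w_i,w_i'$. We now use balance to find suitable $\lambda_j$ knowing only $\bar x$ and $P$. Let $M$ be given by Lemma \ref{lem:ramsey}, let $\eta:=1/(16M^{k+1})$, and fix $0<\delta<1$.

\begin{defn}\label{def:flats}
Let $\bar x$ be an $m$-tuple of distinct points of $P$. For $i=1,\dots,k$, list in increasing order the positive values taken by $\varphi_i$ on the other points of $P$. Let $\Lambda_i(\bar x)$ consist of those values whose position, counted from either end of the list, is a power of $2$ that is at least $\eta\delta n$. Let $\CL(\bar x)$ be the set of all flats
\[ \pr_m^{-1}\Bigl(\pr_m\sum\nolimits_j\lambda_jx_j\Bigr), \]
where the $\lambda_j$ are positive with sum $1$ and $\lambda_i/\lambda_{i-1}\in\Lambda_i(\bar x)$ for all $i$.
\end{defn}

These flats have dimension $\ell$, and $|\CL(\bar x)|=O(\log^k(2/\delta))$.

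\begin{prop}\label{prop:flats}
There is some $c_0=c_0(d)\in(0,1)$ such that the following holds. Let $S\subseteq P$ with $|S|\geq\max(\delta n,4M^2)$. Then for at least $c_0|S|^m$ of the $m$-tuples $\bar x$ of distinct points of $S$, some flat in $\CL(\bar x)$ meets $\core_{c_0}(S)$.
\end{prop}
\begin{proof}
Choose $M$ points of $S$ independently and uniformly. Call the resulting sequence \emph{spread} if its terms are distinct and $\gap_T(a,b)\geq2\eta|S|$ whenever $a$, $b$ and the members of $T$ are distinct terms. A repetition has probability at most $M^2/(2|S|)\leq\frac18$. Given $T$ and $a$, at most $4\eta|S|$ points $b$ satisfy $\gap_T(a,b)<2\eta|S|$. There are at most $M^{k+1}$ choices of indices for $T,a,b$. So the sequence is spread with probability at least $\frac12$.

Call a triple of tuples $(\bar x,\bar w,\bar z)\in S^m\times S^{2k}\times S^{2m}$, indexed as in Lemma \ref{lem:simplex}, \emph{good} if its entries are distinct and:
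\begin{enumerate}
\item each interval $[\varphi_i(w_i),\varphi_i(w_i')]$ meets $\Lambda_i(\bar x)$;
\item for all positive $\lambda_j$ with sum $1$ satisfying \eqref{eq:box}, the point $\pr_m\sum_j\lambda_jx_j$ lies in $\conv(\pr_m\bar z)$.
\end{enumerate}

Every spread sequence contains a good triple. Indeed, take the inner terms of a fast subsequence given by Lemma \ref{lem:ramsey}. Then (2) is Lemma \ref{lem:simplex}. For (1), the quadruple $x_{i-1},w_i,w_i',x_i$ is balanced over $T_i$. Suppose that $\gap_{T_i}(w_i,w_i')\geq\gap_{T_i}(x_{i-1},w_i)$. By Lemma \ref{lem:block}, the positions of $\varphi_i(w_i)$ and $\varphi_i(w_i')$ in the list of Definition \ref{def:flats} are $r=\gap_{T_i}(x_{i-1},w_i)$ and $r'=r+\gap_{T_i}(w_i,w_i')$. So $r'\geq2r$ and $r'\geq2\eta|S|$. The power of $2$ in $(r'/2,r']$ lies between $r$ and $r'$ and exceeds $\eta\delta n$, as required. If instead $\gap_{T_i}(w_i,w_i')\geq\gap_{T_i}(w_i',x_i)$, we argue in the same way from the other end of the list.

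By the union bound over indices, a uniformly random triple is good with probability at least $c_1:=1/(2M^{3m+2k})$. Hence at least a $c_1/2$ fraction of the pairs $(\bar x,\bar w)$ form a good triple with at least a $c_1/2$ fraction of the tuples $\bar z$. The tuples $\bar x$ occurring in such pairs make up at least a $c_1/2$ fraction of $S^m$.

Fix such a pair. Using (1), choose $\lambda_j$ satisfying \eqref{eq:box} with $\lambda_i/\lambda_{i-1}\in\Lambda_i(\bar x)$ for all $i$, and let $y'=\pr_m\sum_j\lambda_jx_j$. By (2), every closed halfspace containing $y'$ contains an entry of $\pr_m\bar z$ for at least a $c_1/2$ fraction of the tuples $\bar z$. So it contains at least a $c_1/(4m)$ fraction of $\pr_mS$. By Lemma \ref{lem:lift}, the flat $\pr_m^{-1}(y')\in\CL(\bar x)$ meets $\core_{c_0}(S)$, where $c_0:=c_1/(4m(\ell+1))$.
\end{proof}

\section{A selection theorem for depth}\label{sec:selection}

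In this section we prove Theorem \ref{thm:selection}. Let $\mu$ be the uniform probability measure on $P$, and let
\[ \Phi:=\max_{y}\ \EE_{C\sim\pi}\dep(y,C). \]
By Markov's inequality, for all $y\in\RR^d$ and $0<t\leq1$ we have
\begin{equation}\label{eq:markov}
\pi\{C:y\in\core_t(C)\}\leq\Phi/t .
\end{equation}

Below, $\omega=(C_0,\dots,C_\ell)$ is distributed according to $\pi^{\ell+1}$, and $\bar x$ is uniform in $P^m$. Let $I_\omega:=C_0\cap\dots\cap C_\ell$, and let $p(\bar x)$ be the probability that $C\sim\pi$ contains all entries of $\bar x$. We will estimate the quantity
\[ W:=\EE_\omega\,\mu(I_\omega)^m=\EE_{\bar x}\,p(\bar x)^{\ell+1} \]
in two ways. Since $\EE_{\bar x}\,p(\bar x)=\eps^m$, Jensen's inequality gives
\begin{equation}\label{eq:lower}
W\geq\eps^{m(\ell+1)}.
\end{equation}
Let $\delta:=\frac12\eps^{m(\ell+1)}$, and define $\CL(\bar x)$ using this $\delta$. As $n$ is large, we may assume $\delta n\geq4M^2$. Fix $\theta=\theta(d,\gamma)\in(0,1]$ with $4\theta m(\ell+1)\leq\gamma$.

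\subsection{Choosing a subset of the intersection}

For non-empty $S\subseteq I_\omega$, let
\[ \sigma_\omega(S):=\min\Bigl\{\frac{|C_a\cap H|}{\eps n}:0\leq a\leq\ell,\ H\text{ a closed halfspace containing }S\Bigr\}. \]
Note that $\mu(S)\leq\sigma_\omega(S)\leq1$. If $I_\omega\neq\emptyset$, choose a non-empty $S_\omega\subseteq I_\omega$ maximizing $\mu(S)^m\sigma_\omega(S)^{-\theta}$. Let $V_\omega$ be the maximum, and let $\tau_\omega$ be the number of the form $2^{-j}$ with $\tau_\omega/2<\sigma_\omega(S_\omega)\leq\tau_\omega$. Put $c_2:=\frac12c_0^{m/\theta}$.

\begin{claim}\label{cl:deep}
For every $a$ we have $\core_{c_0}(S_\omega)\subseteq\core_{c_2\tau_\omega}(C_a)$.
\end{claim}
\begin{proof}
Let $H$ be a closed halfspace containing a point of $\core_{c_0}(S_\omega)$, and let $S'=S_\omega\cap H$. Then $\mu(S')\geq c_0\mu(S_\omega)$, so maximality gives $\sigma_\omega(S')\geq c_0^{m/\theta}\sigma_\omega(S_\omega)\geq c_2\tau_\omega$. On the other hand, $\sigma_\omega(S')\leq|C_a\cap H|/(\eps n)$.
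\end{proof}

Call $\omega$ \emph{large} if $I_\omega\neq\emptyset$ and $\mu(S_\omega)\geq\delta$.

\begin{claim}\label{cl:large}
$W\leq2\delta^{-\theta}\,\EE_\omega\bigl[\mu(S_\omega)^m\,\mathbf 1_{\omega\text{ large}}\bigr]$.
\end{claim}
\begin{proof}
Suppose $I_\omega\neq\emptyset$. Taking $S=I_\omega$ shows that $\mu(I_\omega)^m\leq V_\omega$. If $\omega$ is large, then $V_\omega\leq\delta^{-\theta}\mu(S_\omega)^m$. If not, then $V_\omega\leq\mu(S_\omega)^{m-\theta}<\delta\leq W/2$, by \eqref{eq:lower}. Now take expectations.
\end{proof}

\subsection{Counting descriptions}

Let $\bar x$ have distinct entries and let $0<\tau\leq1$. Say that a set $C$ containing the entries of $\bar x$ is \emph{$\tau$-shallow at $\bar x$} if these entries lie in a closed halfspace $H$ with $|C\cap H|\leq\tau|C|$. Let $q_\tau(\bar x)$ be the $\pi$-measure of such sets. Let $\Omega_\tau(\bar x)$ be the set of all $\omega$ such that:
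\begin{enumerate}
\item[(a)] every $C_a$ contains the entries of $\bar x$;
\item[(b)] some $C_a$ is $\tau$-shallow at $\bar x$;
\item[(c)] some flat in $\CL(\bar x)$ meets $\bigcap_a\core_{c_2\tau}(C_a)$.
\end{enumerate}
If $\bar x$ has a repeated entry, put $q_\tau(\bar x)=0$ and $\Omega_\tau(\bar x)=\emptyset$.

Let $\omega$ be large. Apply Proposition \ref{prop:flats} to $S_\omega$, and let $\bar x$ be any of the tuples it provides. Then $\omega\in\Omega_{\tau_\omega}(\bar x)$: condition (a) is clear, (b) holds because $\sigma_\omega(S_\omega)\leq\tau_\omega$, and (c) holds by Claim \ref{cl:deep}. These tuples have measure at least $c_0\mu(S_\omega)^m$, and $\tau_\omega\geq\delta$. So Claim \ref{cl:large} gives
\begin{equation}\label{eq:sum}
W\leq\frac{2\delta^{-\theta}}{c_0}\sum_{\tau}\EE_{\bar x}\,\pi^{\ell+1}(\Omega_\tau(\bar x)),
\end{equation}
where $\tau$ ranges over the $O(\log(1/\eps))$ numbers of the form $2^{-j}$ in $[\delta,1]$.

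\begin{claim}\label{cl:count}
For every $0<\tau\leq 1$ we have
\[ \EE_{\bar x}\,\pi^{\ell+1}(\Omega_\tau(\bar x))=O\Bigl(\log^k(1/\eps)\;W^{\frac{\ell}{\ell+1}}\,(\Phi^\ell\eps^m)^{\frac1{\ell+1}}\Bigr). \]
\end{claim}
\begin{proof}
Fix $\bar x$ with distinct entries. Conditions (a) and (b) give
\[ \pi^{\ell+1}(\Omega_\tau(\bar x))\leq(\ell+1)\,q_\tau(\bar x)\,p(\bar x)^\ell . \]
Conditions (a) and (c), together with \eqref{eq:markov} and Lemma \ref{lem:helly} applied in each flat, give
\[ \pi^{\ell+1}(\Omega_\tau(\bar x))\leq|\CL(\bar x)|\,(\ell+1)\,\frac{\Phi}{c_2\tau}\,p(\bar x)^\ell . \]
Taking the geometric mean of these bounds with weights $\frac1{\ell+1}$ and $\frac{\ell}{\ell+1}$, we obtain
\[ \pi^{\ell+1}(\Omega_\tau(\bar x))=O\Bigl(\log^k(1/\eps)\,(\Phi/\tau)^{\frac{\ell}{\ell+1}}\,q_\tau(\bar x)^{\frac1{\ell+1}}\,p(\bar x)^\ell\Bigr). \]
By H\"older's inequality,
\[ \EE_{\bar x}\bigl[q_\tau(\bar x)^{\frac1{\ell+1}}\,p(\bar x)^\ell\bigr]\leq\bigl(\EE_{\bar x}\,q_\tau(\bar x)\bigr)^{\frac1{\ell+1}}\,W^{\frac{\ell}{\ell+1}}. \]
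Finally, applying Lemma \ref{lem:shallow} to each $C$ and then using \eqref{eq:param}, we get
\[ \EE_{\bar x}\,q_\tau(\bar x)=O\bigl(\tau^{m-\lfloor d/2\rfloor}\eps^m\bigr)=O(\tau^\ell\eps^m). \]
The powers of $\tau$ cancel, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selection}]
By \eqref{eq:sum} and Claim \ref{cl:count}, there is some $B\geq1$ with $B=O(\delta^{-\theta}\log^m(1/\eps))$ such that
\[ W\leq B\,W^{\frac{\ell}{\ell+1}}(\Phi^\ell\eps^m)^{\frac1{\ell+1}}, \]
that is, $W\leq B^{\ell+1}\Phi^\ell\eps^m$. Comparing with \eqref{eq:lower}, we get
\[ \Phi\geq\eps^mB^{-(\ell+1)/\ell}\geq\eps^mB^{-2}. \]
By the choice of $\theta$ we have $B^2=O(\eps^{-\gamma/2}\log^{2m}(1/\eps))=O(\eps^{-\gamma})$.
\end{proof}

\section{From depth to weak nets}\label{sec:nets}

\begin{prop}\label{prop:nets}
Let $\mathcal C$ be a finite family of finite non-empty subsets of $\RR^d$, and let $0<\Phi\leq1$. Assume that for every probability distribution $\pi$ on $\mathcal C$ there is some $y$ with $\EE_{C\sim\pi}\dep(y,C)\geq\Phi$. Then some set of $O(\Phi^{-1}\log^5(2/\Phi))$ points meets $\conv(C)$ for every $C\in\mathcal C$.
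\end{prop}
\begin{proof}
The vector $(\dep(y,C))_{C\in\mathcal C}$ takes only finitely many values as $y$ varies. By the minimax theorem there is a finitely supported probability measure $\nu$ on $\RR^d$ with $\EE_{y\sim\nu}\dep(y,C)\geq\Phi$ for all $C\in\mathcal C$.

Let $t$ range over the numbers $2^{-j}$ in $(\Phi/4,1]$, and let $r=O(\log(2/\Phi))$ be the number of them. Any depth that is at least $\Phi/2$ lies in $[t,2t)$ for one of these $t$. Hence for each $C$ we have
\[ \Phi\leq\frac\Phi2+\sum_t2t\,\nu(\core_t(C)), \]
and so $\nu(\core_t(C))\geq\beta_t:=\Phi/(4rt)$ for some $t$. By Corollary \ref{cor:sandwich}, $\conv(C)$ then contains a member of $\CQ_t$ of $\nu$-measure at least $\beta_t$.

For each $t$ with $\beta_t\leq1$, Fact \ref{fac:vc}(1) provides a set meeting all members of $\CQ_t$ of measure at least $\beta_t$. Its size is
\[ O\bigl(t^{-1}\log^2(2/t)\cdot\beta_t^{-1}\log(2/\beta_t)\bigr)=O\bigl(\Phi^{-1}\log^4(2/\Phi)\bigr). \]
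The union of these sets is as required.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Decreasing $\eps$ by a factor of at most $2$, we may assume that $1/\eps$ is an integer. Let $P$ be finite and non-empty. Repeating every point the same number of times, write $P$ as a sequence $(p_1,\dots,p_n)$, where $\eps n$ is an integer and $n$ is as large as Theorem \ref{thm:selection} requires.

Choose generic sets $P^{(j)}=\{p_1^{(j)},\dots,p_n^{(j)}\}$ with $p_i^{(j)}\to p_i$ as $j\to\infty$. By Theorem \ref{thm:selection} (with $\gamma/2$ in place of $\gamma$) and Proposition \ref{prop:nets}, each $P^{(j)}$ has a weak $\eps$-net $Y^{(j)}$ of size $O(\eps^{-m-\gamma})$. We may assume that $Y^{(j)}\subseteq\conv(P^{(j)})$. Passing to a subsequence, we may also assume that these nets have the same size and converge, as tuples, to some $Y$.

Let $F$ be a convex set containing $p_i$ for all $i$ in an index set $I$ of size $\eps n$. For each $j$, some point of $Y^{(j)}$ lies in $\conv\{p_i^{(j)}:i\in I\}$. Taking a limit, some point of $Y$ lies in $\conv\{p_i:i\in I\}\subseteq F$.
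\end{proof}

\section{One-sided approximants}\label{sec:approx}

In this section $d\geq1$ and $P$ are arbitrary. We replace Lemma \ref{lem:helly} by the sharp form of the fractional Helly theorem.

\begin{fact}[Kalai \cite{Kal}, Eckhoff \cite{Eck}]\label{fac:kalai}
Consider a probability distribution on finitely many non-empty convex sets in $\RR^d$. If $d+1$ independently chosen sets have empty intersection with probability at most $b$, then some point belongs to sets of total probability at least $1-b^{1/(d+1)}$.
\end{fact}

This is usually stated for the $(d+1)$-element subfamilies of an unweighted family. The version above follows by repeating the sets in proportion to their weights and passing to the limit.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
It suffices to find a one-sided $2\eps$-approximant. Let $\mu$ be the uniform probability measure on $P$, let $t:=\eps^{d+1}/(d+1)$, and let $\pi$ be any probability distribution on the non-empty subsets of $P$. For $\omega=(C_0,\dots,C_d)$ let $I_\omega=\bigcap_aC_a$. If $\mu(I_\omega)\geq\eps^{d+1}$, then a centerpoint of $I_\omega$ lies in $\core_t(C_a)$ for every $a$.

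For $x\in P$ put
\[ p(x):=\pi\{C:x\in C\},\qquad b(x):=\pi^{d+1}\{\omega:x\in I_\omega,\ \mu(I_\omega)<\eps^{d+1}\}. \]
Then $\EE_x\,p(x)=\EE_{C\sim\pi}\,\mu(C)$ and $\EE_x\,b(x)\leq\eps^{d+1}$. By Jensen's inequality, some $x$ satisfies
\[ p(x)-b(x)^{1/(d+1)}\geq\EE_{C\sim\pi}\,\mu(C)-\eps . \]
If $p(x)>0$, apply Fact \ref{fac:kalai} to the sets $\core_t(C)$, with $\pi$ conditioned on $x\in C$. This gives a point $y$ with
\[ \pi\{C:y\in\core_t(C)\}\geq p(x)-b(x)^{1/(d+1)}\geq\EE_{C\sim\pi}\,\mu(C)-\eps . \]
If $p(x)=0$, any $y$ satisfies this.

By the minimax theorem there is a finitely supported probability measure $\nu$ with $\nu(\core_t(C))\geq\mu(C)-\eps$ for every non-empty $C\subseteq P$. Let $Y$ be given by Fact \ref{fac:vc}(2) for $\CQ_t$, $\nu$ and $\beta=\eps$. Its size is $O(\eps^{-(d+3)}\log^2(1/\eps))$. Let $F$ be convex with $C:=P\cap F$ non-empty. By Corollary \ref{cor:sandwich}, some $Q\in\CQ_t$ satisfies $\core_t(C)\subseteq Q\subseteq F$. Therefore $|Y\cap F|/|Y|\geq\nu(Q)-\eps\geq\mu(C)-2\eps$.
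\end{proof}

The gap between Theorem \ref{thm:main} and Fact \ref{fac:known}(4) remains large. By Proposition \ref{prop:nets}, any improvement of the exponent in Theorem \ref{thm:selection} carries over to weak nets. Since Lemma \ref{lem:shallow} already gives a saving for tuples of $\lfloor d/2\rfloor+1$ points, we ask the following.

\begin{prob}
Does Theorem \ref{thm:selection} hold with exponent $d/2+O(1)$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{ABFK} N. Alon, I. B\'ar\'any, Z. F\"uredi and D. J. Kleitman, \emph{Point selections and weak $\eps$-nets for convex hulls}, Combin. Probab. Comput. \textbf{1} (1992), 189--200.

\bibitem{AKNSS} N. Alon, H. Kaplan, G. Nivasch, M. Sharir and S. Smorodinsky, \emph{Weak $\eps$-nets and interval chains}, J. ACM \textbf{55} (2008), Art. 28.

\bibitem{AK} N. Alon and D. J. Kleitman, \emph{Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem}, Adv. Math. \textbf{96} (1992), 103--112.

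\bibitem{BLN} B. Bukh, P.-S. Loh and G. Nivasch, \emph{Classifying unavoidable Tverberg partitions}, J. Comput. Geom. \textbf{8} (2017), 174--205.

\bibitem{BM} B. Bukh and J. Matou\v{s}ek, \emph{Erd\H{o}s--Szekeres-type statements: Ramsey function and decidability in dimension 1}, Duke Math. J. \textbf{163} (2014), 2243--2270.

\bibitem{BMN} B. Bukh, J. Matou\v{s}ek and G. Nivasch, \emph{Lower bounds for weak epsilon-nets and stair-convexity}, Israel J. Math. \textbf{182} (2011), 199--228.

\bibitem{BN} B. Bukh and G. Nivasch, \emph{One-sided epsilon-approximants}, in: A Journey Through Discrete Mathematics, Springer, 2017, 343--356.

\bibitem{CEG} B. Chazelle, H. Edelsbrunner, M. Grigni, L. Guibas, M. Sharir and E. Welzl, \emph{Improved bounds on weak $\eps$-nets for convex sets}, Discrete Comput. Geom. \textbf{13} (1995), 1--15.

\bibitem{CST} A. Chernikov, S. Starchenko and M. E. M. Thomas, \emph{Ramsey growth in some NIP structures}, J. Inst. Math. Jussieu \textbf{20} (2021), 1--29.

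\bibitem{CS} K. L. Clarkson and P. W. Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom. \textbf{4} (1989), 387--421.

\bibitem{Eck} J. Eckhoff, \emph{An upper-bound theorem for families of convex sets}, Geom. Dedicata \textbf{19} (1985), 217--227.

\bibitem{FS} J. Fox and B. Sudakov, \emph{Dependent random choice}, Random Structures Algorithms \textbf{38} (2011), 68--99.

\bibitem{HW} D. Haussler and E. Welzl, \emph{$\eps$-nets and simplex range queries}, Discrete Comput. Geom. \textbf{2} (1987), 127--151.

\bibitem{Kal} G. Kalai, \emph{Intersection patterns of convex sets}, Israel J. Math. \textbf{48} (1984), 161--174.

\bibitem{KL} M. Katchalski and A. Liu, \emph{A problem of geometry in $\RR^n$}, Proc. Amer. Math. Soc. \textbf{75} (1979), 284--288.

\bibitem{KPW} J. Koml\'os, J. Pach and G. Woeginger, \emph{Almost tight bounds for $\eps$-nets}, Discrete Comput. Geom. \textbf{7} (1992), 163--173.

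\bibitem{Kup} A. Kupavskii, \emph{The VC-dimension of $k$-vertex $d$-polytopes}, Combinatorica \textbf{40} (2020), 869--874.

\bibitem{LLS} Y. Li, P. M. Long and A. Srinivasan, \emph{Improved bounds on the sample complexity of learning}, J. Comput. System Sci. \textbf{62} (2001), 516--527.

\bibitem{Mat} J. Matou\v{s}ek, \emph{Lectures on Discrete Geometry}, Graduate Texts in Mathematics 212, Springer, 2002.

\bibitem{MW} J. Matou\v{s}ek and U. Wagner, \emph{New constructions of weak $\eps$-nets}, Discrete Comput. Geom. \textbf{32} (2004), 195--206.

\bibitem{MR} N. H. Mustafa and S. Ray, \emph{Weak $\eps$-nets have basis of size $O(1/\eps\log(1/\eps))$ in any dimension}, Comput. Geom. \textbf{40} (2008), 84--91.

\bibitem{Por} A. P\'or, \emph{Universality of vector sequences and universality of Tverberg partitions}, arXiv:1805.07197.

\bibitem{Rub2} N. Rubin, \emph{An improved bound for weak epsilon-nets in the plane}, J. ACM \textbf{69} (2022), Art. 32.

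\bibitem{Rubd} N. Rubin, \emph{Stronger bounds for weak epsilon-nets in higher dimensions}, Proc. 53rd ACM Symposium on Theory of Computing (2021), 989--1002; full version arXiv:2104.12654.

\end{thebibliography}

\end{document}
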